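\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,enumerate,amsthm}
\usepackage[hmarginratio=2:2]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\OK}{\mathcal O_K}
\newcommand{\pK}{\mathfrak p}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Nm}{\mathrm N}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Gal}{\operatorname{Gal}}

\begin{document}

\title{Computing elliptic curves with prescribed bad primes\\ in polynomial time, uniformly in the number field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a deterministic algorithm that lists the elliptic curves over any number field $K$ with good
reduction outside a finite set $S$. Its running time is polynomial in the discriminant of $K$ and the
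norm of $S$, with an exponent independent of the degree of $K$. The same holds for $S$--unit
equations and, when $S$ contains the primes above $2$, for hyperelliptic curves of fixed genus. The
main ingredient is a height bound for $S$--unit equations that is singly exponential in the degree.
All results are unconditional.
\end{abstract}

\section{Introduction}

Fix a number field $K$ and a finite set $S$ of its prime ideals. Shafarevich showed that only finitely
many elliptic curves over $K$, up to isomorphism, have good reduction outside $S$. There are several
ways to find them. Cremona and Lingham \cite{CL} search for $S$--integral points on auxiliary curves,
and need Mordell--Weil groups to do so. Over $\QQ$ one can use modularity \cite{vKM} or Thue--Mahler
equations \cite{BGR}. Koutsianas \cite{Kou} treats every $K$ by solving
\begin{equation}\label{unit}
x+y=1,\qquad x,y\ \text{$S$--units},
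\end{equation}
in all possible 2--division fields; see also \cite{AKM}, and \cite{Sma} for genus 2. Solvers for
(\ref{unit}) start from a bound given by linear forms in logarithms and reduce it by de Weger's method
\cite{dW}. This works well for small fields, but no polynomial bound for the cost is known to us.

We ask how hard the problem is when the field is part of the input. Write
$$d=[K:\QQ],\qquad D=|\mathrm{disc}\,K|,\qquad N=\prod_{\pK\in S}\Nm\pK,\qquad Q=2DN.$$
The input consists of a multiplication table for a $\ZZ$--basis of $\OK$ and generators for the primes
of $S$. \emph{Polynomial time} means a number of bit operations bounded by a fixed polynomial in $Q$
and the length of the input.

\begin{theorem}\label{ThmCurves}
There is a deterministic algorithm which, given any $K$ and $S$, lists in polynomial time the
isomorphism classes of elliptic curves over $K$ with good reduction outside $S$.

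For each fixed $g\geq2$ the same is true for hyperelliptic curves of genus $g$, in particular for all
curves of genus $2$, provided that $S$ contains the primes above $2$.
\end{theorem}

The output can contain a positive power of $Q$ curves (Section \ref{Examples}), so the theorem is
optimal apart from the exponent. It rests on the following two results.

\begin{theorem}\label{ThmSolve}
There is a deterministic algorithm which, given any $K$ and $S$, lists the solutions of
(\ref{unit}) in $K$ in polynomial time.
\end{theorem}

\begin{theorem}\label{ThmHeight}
Let $h_K$ be $d$ times the absolute logarithmic height, and put $s=d+|S|$. Every solution of
(\ref{unit}) in $K$ satisfies
$$h_K(x)\leq e^{725s}\,D^{1/2}\Bigl(2+\frac{\log D}{d}\Bigr)^{d}N^{1/3}\prod_{\pK\in S}\log\Nm\pK.$$
In particular $h_K(x)\leq Q^{1048}$, and $h_K(x)\leq C_\epsilon^{\,d}D^{1/2+\epsilon}N^{1/3+\epsilon}$
for every $\epsilon>0$, with $C_\epsilon$ effective and depending only on $\epsilon$.
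\end{theorem}

\begin{corollary}\label{CorJ}
If $E/K$ has good reduction outside $S$, then $h_K(j_E)\leq C_\epsilon^{\,d}(DN)^{3+\epsilon}$.
Hence $h_K(j_E)\leq Q^{c}$ for an effective absolute constant $c$.
\end{corollary}

The new feature of these bounds is their dependence on $d$. The earlier bounds known to us that apply
to all fields, such as those of Gy\H ory and Yu \cite{GY} for (\ref{unit}) and of von K\"anel
\cite{vK} for hyperelliptic curves, contain a factor at least as large as $d^{cd}$. In a class field
tower this exceeds every power of $D$. The exponent $1/3$ is due to Stewart and Yu \cite{SY} over
$\QQ$, and was extended to a fixed number field by Scoones \cite{Sco}. For elliptic curves over $\QQ$,
modularity gives better exponents than Corollary \ref{CorJ} (\cite{MP}, \cite{Pas}).

Very recently OpenAI announced an effective form of Vojta's conjecture for points of bounded degree;
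the statement is reproduced in \cite[Theorem 2.2]{JOP}. For bounded $d$ it gives far stronger height
bounds than ours, and then a direct search takes polynomial time. However, that statement does not
bound the growth of its constants with the degree, so it does not imply our theorems. We do not use it.

Our algorithm keeps the plan of \cite{Kou}, and we control the cost of each part:
\begin{enumerate}
\item[$\bullet$] List the fields $L/K$ that the branch points of a curve can generate.
\item[$\bullet$] Solve (\ref{unit}) in each $L$, by a height bound followed by a sieve.
\item[$\bullet$] Build the curves over $L$ and descend them to $K$.
\end{enumerate}
No class group, unit group or Mordell--Weil group is computed.

Several ideas come from earlier work. Using the box principle to replace a unit by a high power is due
to Bombieri \cite{Bom} and Bombieri--Cohen \cite{BC}; Bilu and Bugeaud \cite{BB} combined it with
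linear forms in two logarithms. Our determinant is of the kind introduced by Laurent \cite{Lau}, and
Bugeaud \cite{Bug} treated several finite places at once. We treat all places at once, finite and
infinite, each weighted by how close $x$ is to $1$ there. This removes the factor $d^{cd}$. The sieve
turns the gap principle behind Evertse's count of solutions \cite{Eve} into an algorithm, much as
Lenstra \cite{LenD} did for divisors in residue classes.

We fall well short of the uniform $abc$ conjecture \cite{GS}, which predicts $h_K(x)=O(\log Q)$. We
prove nothing for non--hyperelliptic curves, and our constants are too large for practical use.

Section \ref{Notation} fixes notation and Section \ref{Fields} lists the fields. Section \ref{Bound}
proves Theorem \ref{ThmHeight}, Section \ref{Sieve} proves Theorem \ref{ThmSolve}, and Section
\ref{Curves} proves Theorem \ref{ThmCurves} and Corollary \ref{CorJ}. We end with examples.

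\section{Notation--Basic tools}\label{Notation}

For a place $v$ of $K$, let $|\cdot|_v$ extend the usual absolute value of $\QQ_v$, and put
$d_v=[K_v:\QQ_v]$. Then $d_\pK\log|x|_\pK=-\ord_\pK(x)\log\Nm\pK$, and for $x\in K^*$,
$$\sum_vd_v\log|x|_v=0,\qquad h_K(x)=\sum_vd_v\log^+|x|_v=\frac12\sum_vd_v\bigl|\log|x|_v\bigr|.$$
We have $h_K(1/x)=h_K(x)$ and $|h_K(1-x)-h_K(x)|\leq d\log2$. Minkowski's bound gives $2^d\leq 2D$, so
\begin{equation}\label{sQ}
2^s\leq Q.
\end{equation}
The \emph{house} of $\alpha\in K$ is $\max_{v\mid\infty}|\alpha|_v$. The group $K(S,2)$ consists of the
classes in $K^*/K^{*2}$ of even valuation outside $S$. For an extension $L/K$, we write $S_L$ for the
set of primes above $S$, and $d_L,D_L,N_L$ for the quantities attached to $(L,S_L)$.

We use Minkowski's theorem in the following form.

\begin{lemma}\label{Mink}
Let $\fa$ be a fractional ideal and let $b_v>0$, for $v\mid\infty$, satisfy
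$\prod b_v^{d_v}\geq D^{1/2}\Nm\fa$. Then some nonzero $\alpha\in\fa$ has $|\alpha|_v\leq b_v$ for all
$v\mid\infty$.
\end{lemma}

The following computational facts are standard. All the algorithms are deterministic.
\begin{enumerate}[(A)]
\item Linear algebra and ideal arithmetic in a number field, approximation of its embeddings, and
factorization of polynomials over it take time polynomial in the length of the data, the field being
part of the data. The primes above $p$ can be found in time polynomial in this length and $p$. Given an
order and the factorization of its discriminant, the maximal order can be found in time polynomial in
the length of the data. See \cite{LenA}.
\item For a rational lattice of rank $n$, a shortest nonzero vector can be found in time $2^{O(n)}$
\cite{MV}. The $k$ lattice points in a given ball can be listed in time $2^{O(n)}(k+1)$ \cite{DPV}.
Both bounds are up to a factor polynomial in the length of the data.
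\end{enumerate}
Our Euclidean norms involve real numbers. We apply (B) to a rational approximation that changes the
length of every vector by a factor of at most $2$. The logarithms of the eigenvalues of our Gram
matrices are polynomially bounded, so polynomial precision is enough. We thereby lose a factor of at
most $4$ in lengths.

\begin{lemma}\label{Small}
Let $B\geq1$. At most $(3B)^d$ elements of $\OK$ have house at most $B$. A list containing them can be
computed in time polynomial in $(2B)^d$ and the length of the input.
\end{lemma}

\begin{proof}
Put $\|\alpha\|^2=\frac1d\sum_{v\mid\infty}d_v|\alpha|_v^2$. A nonzero integer has
$\|\alpha\|\geq|\Nm\alpha|^{1/d}\geq1$. By packing, the ball of radius $R$ contains at most $(1+2R)^d$
integers. Take $R=B$ for the first claim, and use (B) with $R=4B$ for the second.
\end{proof}

\section{Computation of the Division Fields}\label{Fields}

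Let $L/K$ have degree $n$ and be unramified outside $S$. At a prime $\mathfrak P$ of ramification index
$e$, the exponent of the different is at most $e-1+\ord_{\mathfrak P}(e)$. Since $e\mid n!$, this gives
\begin{equation}\label{DL}
D_LN_L\leq\bigl((n!)^dDN\bigr)^n\leq Q^{O_n(1)}.
\end{equation}

\begin{proposition}\label{PropFields}
Fix $n$. The extensions $L/K$ of degree $n$ unramified outside $S$ can be listed in polynomial time,
possibly with repetitions, together with $\mathcal O_L$ and $S_L$.
\end{proposition}

\begin{proof}
Let $L$ be such a field and put $B=13D_L^{1/d_L}$. By van der Corput's form of Minkowski's theorem,
$\mathcal O_L$ has at least $B^{d_L}D_L^{-1/2}$ elements of house at most $B$. There are at most $2^n$
fields $F$ with $K\subset F\subsetneq L$, and by Lemma \ref{Small} each contains at most
$(3B)^{d_L/2}$ of these elements. Since $B^{d_L}D_L^{-1/2}>2^n(3B)^{d_L/2}$, we have $L=K(\theta)$ for
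an integer $\theta$ of house at most $B$.

By (\ref{DL}), $B\leq B_0:=13\,n!\,(DN)^{1/d}$. So the minimal polynomial of $\theta$ over $K$ has
coefficients in $\OK$ of house at most $(2B_0)^n$, and its discriminant has norm at most
$(2B_0)^{n^2d}\leq Q^{O_n(1)}$ in absolute value. We list the candidate polynomials by Lemma
\ref{Small}, and keep the irreducible ones that obey this discriminant bound. For each, we factor the
discriminant of the order $\OK[\theta]$ by trial division. By (A) we then compute $\mathcal O_L$ and
$S_L$, and check the ramification.
\end{proof}

\begin{proposition}\label{PropSelmer}
Representatives for all classes of $K(S,2)$ can be listed in polynomial time.
\end{proposition}

\begin{proof}
If $\delta$ represents such a class, then $\delta\OK=\mathfrak s\mathfrak c^2$ with $\mathfrak s$
integral and $\Nm\mathfrak s\leq N$. Put $B=(DN)^{1/d}$. Lemma \ref{Mink} gives a nonzero
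$\alpha\in\mathfrak c^{-1}$ with $|\alpha|_v\leq(B/|\delta|_v)^{1/2}$ for $v\mid\infty$. Then
$\delta\alpha^2$ is an integer of house at most $B$. We list the candidates by Lemma \ref{Small}, keep
the nonzero ones of absolute norm at most $DN$, and test their valuations by trial division.
\end{proof}

\section{Bounding the solutions of $S$--unit equations}\label{Bound}

Let $x\in K\setminus\{0,1\}$ have height $H:=h_K(x)\geq3d$. We measure how close $x$ is to $1$ by
$$m_v=\log^+\frac1{|1-x|_v}\quad(v\nmid\infty),\qquad m_v=\log^+\frac1{2|1-x|_v}\quad(v\mid\infty).$$
Then
$$m:=\sum_vd_vm_v\geq h_K(1-x)-d\log2\geq H-2d\log2\geq H/2.$$
Given $T>0$ we put $T_v=Tm_v/m$, so that $\sum_vd_vT_v=T$.

We first show that an approximate $M$--th root of $1/x$ cannot be close to $1$ at the same places as
$x$, in the same proportions. We then show that such a root exists whenever $x$ is a large solution
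of (\ref{unit}).

\subsection{Approximate roots are not close to $1$}

\begin{proposition}\label{PropDet}
Let $M\geq32$ be real. Let $\beta\in K\setminus\{0,1\}$ satisfy $|\beta-1|_v\leq e^{-T_v}$ whenever
$m_v>0$. Put
$$\varepsilon_v=\log|\beta|_v+\frac1M\log|x|_v,\qquad \varepsilon=\sum_vd_v|\varepsilon_v|.$$
Then $T\leq102(\varepsilon+6d)$.
\end{proposition}

\begin{proof}
Suppose that $T>102(\varepsilon+6d)$. Put $\theta=m/T$, so that $H\leq2\theta T$ and
$m_v=\theta T_v$. We have
$$T\leq h_K(\beta-1)\leq h_K(\beta)+d\leq H/M+\varepsilon+d.$$
Hence $H/M\geq2T/3$ and $M\leq3\theta$. In particular $\theta>10$. Define
$$a=\lfloor\theta\rfloor,\qquad n=\lfloor M/8\rfloor,\qquad J=\Bigl\lceil\frac{3a}{n-1}\Bigr\rceil,
\qquad W=MJ.$$
As $n-1\geq M/16$, we get
$$a\geq 3\theta/4,\qquad J\leq W,\qquad 3a\leq W\leq48a+M\leq51\theta.$$

Let $\mathcal I$ be the set of pairs of integers $(i,k)$ with $0\leq k<J$ and $Mk\leq i<Mk+n$. There
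are $nJ$ such pairs. Their first coordinates are distinct and lie in $[0,W]$. Consider the matrix with
columns indexed by $\mathcal I$ and with the $3a$ rows
$$U_r(i,k)=\binom ir\quad(0\leq r<2a),\qquad V_j(i,k)=\binom ij\beta^ix^k\quad(0\leq j<a).$$

\emph{The rows are linearly independent.} A linear relation gives polynomials $p,q\in K[X]$, with
$\deg p<2a$ and $\deg q<a$, such that $p(i)+q(i)\beta^ix^k=0$ on $\mathcal I$. If both $(i,k)$ and
$(i+1,k)$ lie in $\mathcal I$, then $i$ is a root of
$$p(X+1)q(X)-\beta\,p(X)q(X+1).$$
This polynomial has degree less than $3a$ and at least $(n-1)J\geq3a$ roots, so it is zero. Since
$\beta\neq1$, the leading coefficients show that $p=0$ or $q=0$. The other polynomial then has $nJ$
roots, so it is zero too.

Let $\Delta\neq0$ be a minor of size $3a$. We estimate it at every place, using $\binom ir\leq2^W$.
Put $\chi_v=1$ for $v\mid\infty$ and $\chi_v=0$ otherwise.

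\emph{Places with $m_v=0$.} We have $\log|\beta^ix^k|_v=i\varepsilon_v+(k-i/M)\log|x|_v$, and
$-1/8\leq k-i/M\leq0$. Therefore
$$|V_j(i,k)|_v\leq2^{\chi_vW}\exp\Bigl(W|\varepsilon_v|+\tfrac18\log^+|1/x|_v\Bigr).$$

\emph{Places with $m_v>0$.} The binomial theorem gives
$$V_j(i,k)=\beta^j\sum_{r\geq j}\binom rj(\beta-1)^{r-j}\binom ir+\binom ij\beta^i(x^k-1).$$
The terms with $r<2a$ form a linear combination of the rows $U_r$, so we may delete them without
changing $\Delta$. In the remaining terms $r-j>a$, whence $|\beta-1|_v^{r-j}\leq e^{-aT_v}$. Also
$|x-1|_v\leq e^{-m_v}\leq e^{-aT_v}$. For finite $v$, the new entry is thus at most $e^{-aT_v}$.
For infinite $v$ we use
$$|\beta|_v\leq2,\qquad |x^k-1|_v\leq2^k|x-1|_v,\qquad\sum_r\binom rj\binom ir=2^{i-j}\binom ij\leq4^W,$$
and find that the new entry is at most $2\cdot8^We^{-aT_v}\leq16^We^{-aT_v}$.

Now expand the determinant. Since $(3a)!\,2^{2aW}16^{aW}\leq e^{6aW}$, both cases give
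$$\frac1a\log|\Delta|_v\leq-aT_v+W|\varepsilon_v|+\tfrac18\log^+|1/x|_v+6\chi_vW.$$
Multiplying by $d_v$ and summing, the product formula yields
$$\tfrac34\theta T\leq aT\leq W(\varepsilon+6d)+H/8\leq51\theta(\varepsilon+6d)+\tfrac14\theta T.$$
So $T\leq102(\varepsilon+6d)$, a contradiction.
\end{proof}

\subsection{Construction of an approximate root}

\begin{proposition}\label{PropRoot}
Suppose that $x$ and $1-x$ are $S$--units and that $T\leq m$. Let $N_1$ be the product of the norms of
the primes with $\ord_\pK(1-x)>0$, and put
$$P=e^{5s+T}D^{1/2}\Bigl(2+\frac{\log D}d\Bigr)^dN_1\prod_{\pK\in S}\log\Nm\pK.$$
If $H\geq32sP$, then there are $M$ and $\beta$ as in Proposition \ref{PropDet} with
$\varepsilon\leq s$.
\end{proposition}

\begin{proof}
For real $t\geq0$ put
$$\fa_t=\prod_{\pK\in S}\pK^{\lfloor t\ord_\pK x\rfloor},\qquad
f_\pK(t)=\{t\ord_\pK x\}\log\Nm\pK,\qquad f(t)=\sum_{\pK\in S}f_\pK(t),$$
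where braces denote the fractional part. Since $x$ is an $S$--unit,
$\log\Nm\fa_t=t\sum_{v\mid\infty}d_v\log|x|_v-f(t)$. By Lemma \ref{Mink} we can choose a nonzero
$\alpha_t\in\fa_t$ such that, for all $v\mid\infty$,
\begin{equation}\label{uv}
u_v(t):=\log|\alpha_t|_v-t\log|x|_v=\frac{\frac12\log D-f(t)}d-r_v(t)\quad\text{with }r_v(t)\geq0.
\end{equation}
The ideal $\fb_t=\alpha_t\fa_t^{-1}$ is integral, and
\begin{equation}\label{bt}
\log\Nm\fb_t+\sum_{v\mid\infty}d_vr_v(t)=\tfrac12\log D.
\end{equation}
Put $\eta_v=e^{-T_v}/8$ for $v\mid\infty$. We attach to $t$ a label with four parts, and count the
possibilities for each part once the earlier parts are fixed.

\begin{enumerate}[(i)]
\item The integers $\lfloor f_\pK(t)\rfloor$ for $\pK\in S$. There are at most
$\prod_{\pK\in S}2\log\Nm\pK$ possibilities.

\item The ideal $\fb_t$ and the integers $\lfloor r_v(t)\rfloor$. By (\ref{bt}), for any $\kappa>0$
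the number of possibilities is at most $D^{(1+\kappa)/2}\zeta_K(1+\kappa)(1-e^{-1})^{-d}$. Use
$\zeta_K(1+\kappa)\leq(1+1/\kappa)^d$ and take $1/\kappa=1+(\log D)/d$. The number is then at most
$4^dD^{1/2}(2+(\log D)/d)^d$.

\item For each $v\mid\infty$, the integer $\lfloor u_v(t)/\eta_v\rfloor$. For real $v$ we add the sign
of $\alpha_t$ at $v$, and for complex $v$ the integer $\lfloor\arg_v(\alpha_t)/\eta_v\rfloor$, with the
argument in $[0,2\pi)$. By (\ref{uv}), parts (i) and (ii) confine $u_v(t)$ to an interval of length
$\ell=1+|S|/d$. So there are at most $20\ell e^{T_v}$ possibilities at a real place and
$520\ell e^{2T_v}$ at a complex place. The total is at most
$23^de^{|S|}\prod_{v\mid\infty}e^{d_vT_v}$.

\item For each $\pK$ with $m_\pK>0$, the class of the local unit
$\alpha_t\pi_\pK^{-\ord_\pK\alpha_t}$ modulo $\pK^{\nu}$. Here $\pi_\pK$ is a fixed uniformizer and
$\nu=\lceil d_\pK T_\pK/\log\Nm\pK\rceil$. There are at most $N_1\prod_\pK e^{d_\pK T_\pK}$
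possibilities.
\end{enumerate}

Altogether there are at most $P$ labels. Hence two of the numbers $ks/H$, with $k$ an integer in
$[0,P]$, have the same label. Call them $t<t'$, and put
$$\beta=\alpha_t/\alpha_{t'},\qquad M=1/(t'-t).$$
Then $32\leq M\leq H/s$.

For $\pK\notin S$ we have $\varepsilon_\pK=0$, because $\fb_t=\fb_{t'}$. For $\pK\in S$ we have
$d_\pK|\varepsilon_\pK|=|f_\pK(t)-f_\pK(t')|\leq1$. For $v\mid\infty$ we have
$|\varepsilon_v|=|u_v(t)-u_v(t')|\leq\eta_v$. Thus $\varepsilon\leq s$. If $\beta$ were $1$ we would
have $\varepsilon=2H/M\geq2s$, so $\beta\neq1$.

Finally let $m_v>0$. If $v$ is finite, then (ii) and (iv) give $|\beta-1|_v\leq e^{-T_v}$. If $v$ is
infinite, then $\bigl|\log|x|_v\bigr|\leq2|1-x|_v=e^{-m_v}\leq e^{-T_v}$. By (iii), the principal
logarithm of $\beta$ at $v$ has modulus at most $2\eta_v+e^{-T_v}/32\leq e^{-T_v}/3$. This again gives
$|\beta-1|_v\leq e^{-T_v}$.
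\end{proof}

\subsection{Proof of Theorem \ref{ThmHeight}}

The conditions $\ord_\pK(1-x)>0$, $\ord_\pK(x)>0$ and $\ord_\pK(x)<0$ define disjoint subsets of $S$.
Replacing $x$ by $1-x$ or $x/(x-1)$ if necessary, we may assume that $N_1\leq N^{1/3}$. This changes
$h_K(x)$ by at most $d\log2$.

Take $T=715s$, and note that $P\geq e^T$. Suppose that $H\geq32sP$. Then $H\geq3d$ and
$m\geq H/2\geq T$. Propositions \ref{PropRoot} and \ref{PropDet} give $T\leq102(s+6d)\leq714s$, which
is false. So the original solution has height at most $32sP+d\log2\leq e^{5s}P$. This is the first
bound.

The bound $Q^{1048}$ follows from (\ref{sQ}), from $(2+(\log D)/d)^d\leq2^dD^{1/2}$ and from
$\log q\leq q^{2/3}$. For the last bound, note that $2+y\ll_\epsilon e^{\epsilon y}$ for $y\geq0$.
Moreover $e^{725}\log q\leq q^\epsilon$ for $q\geq q_0(\epsilon)$, and $K$ has at most $dq_0$ primes of
norm less than $q_0$. \qed

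\section{A Sieve in Polynomial Time}\label{Sieve}

There are far too many $S$--units below the bound of Theorem \ref{ThmHeight} to try them all. We show
that a large solution is determined by a rough guess of its absolute values, and that it can be
recovered from this guess by finding one short lattice vector.

Let $H_0\geq8d$ be an integer, and let $z=(x,y)$ be a solution of (\ref{unit}) with
$H_0\leq h_K(x)<2H_0$. Consider the linear forms $\ell_1=X$, $\ell_2=Y$, $\ell_3=X+Y$ on $K^2$. Put
$$w_v=\frac{H_0}{4sd_v}\quad(v\mid\infty),\qquad
w_\pK=\Bigl\lceil\frac{H_0}{4s\lceil\log_2\Nm\pK\rceil}\Bigr\rceil\quad(\pK\in S).$$
The \emph{type} of $z$ is the collection of integers
$$k_{i,v}=\Bigl\lceil\frac{\log|\ell_i(z)|_v}{w_v}\Bigr\rceil\quad(v\mid\infty),\qquad
k_{i,\pK}=\Bigl\lfloor\frac{\ord_\pK\ell_i(z)}{w_\pK}\Bigr\rfloor\quad(\pK\in S),\qquad i=1,2.$$

\begin{lemma}\label{Types}
For $i=1,2$ we have $\sum_v|k_{i,v}|\leq61s$. There are $2^{O(s)}$ collections of integers with this
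property.
\end{lemma}

\begin{proof}
Since $\lceil\log_2\Nm\pK\rceil\leq3\log\Nm\pK$, at both kinds of places
$$|k_{i,v}|\leq1+\frac{12s}{H_0}\,d_v\bigl|\log|\ell_i(z)|_v\bigr|.$$
There are at most $s$ places, and $2h_K(\ell_i(z))\leq5H_0$. This proves the inequality. For each $i$
it has at most $2^s\binom{62s}s$ solutions.
\end{proof}

To each such collection we attach a lattice. Put $k_{3,v}=0$ for all $v$, and
$\fa_i=\prod_{\pK\in S}\pK^{w_\pK k_{i,\pK}}$. For $v\mid\infty$ put $A_{i,v}=\exp(w_vk_{i,v})$. For
finite $v$, let $A_{i,v}$ be the maximum of $|\cdot|_v$ on $\fa_i$. Define
$$\mathcal L=\{z'\in K^2:\ell_i(z')\in\fa_i\text{ for }i=1,2,3\},\qquad
\|z'\|^2=\frac1{3d}\sum_{v\mid\infty}d_v\sum_{i=1}^3\frac{|\ell_i(z')|_v^2}{A_{i,v}^2}.$$
This is a Euclidean lattice of rank $2d$.

\begin{proposition}\label{PropGap}
Let $\mathcal L$ be attached to the type of $z$. Then $z\in\mathcal L$ and $\|z\|\leq1$. Every
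$z'\in\mathcal L$ with $\|z'\|\leq4$ lies in $Kz$.
\end{proposition}

\begin{proof}
By construction
$$0\leq d_v\log\frac{A_{i,v}}{|\ell_i(z)|_v}\leq\frac{H_0}{4s},$$
and the middle term is $0$ at finite places outside $S$. This gives the first claim.

Suppose that $\Delta=\det(z,z')\neq0$. For any $i\neq j$ we have
$\Delta=\pm\bigl(\ell_i(z)\ell_j(z')-\ell_j(z)\ell_i(z')\bigr)$. Hence
$|\Delta|_v\leq c_vA_{i,v}A_{j,v}$, where $c_v=1$ for finite $v$ and
$c_v=2\max_k|\ell_k(z')|_v/A_{k,v}$ for infinite $v$. By concavity of the logarithm,
$$\sum_{v\mid\infty}d_v\log c_v\leq\frac d2\log\bigl(12\|z'\|^2\bigr)<3d.$$
At each place choose $i,j$ by omitting an index $k$ for which $|\ell_k(z)|_v$ is largest. The product
formula, applied to $\Delta$ and to $\ell_1(z)\ell_2(z)\ell_3(z)$, gives
$$0\leq3d+\frac{H_0}2-\sum_vd_v\log\max(|x|_v,|y|_v,1)\leq3d+\frac{H_0}2-h_K(x)\leq3d-\frac{H_0}2.$$
This contradicts $H_0\geq8d$.
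\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmSolve}]
By (A) we can test whether a given $x$ is a solution. So it is enough to produce a list of candidates.

Suppose first that $h_K(x)<8d$. Put $B=e^8D^{1/(2d)}$, and apply Lemma \ref{Mink} to
$\fa=\OK\cap x^{-1}\OK$ with $b_v=B/\max(1,|x|_v)$. We get $\alpha\neq0$ such that $\alpha$ and
$\alpha x$ are integers of house at most $B$. By Lemma \ref{Small} and (\ref{sQ}), we can list all
quotients of such integers in polynomial time.

For the other solutions, let $H_0$ run through the numbers $8d\cdot2^r\leq Q^{1048}$ with $r\geq 0$.
For each collection in Lemma \ref{Types}, compute $\mathcal L$. By (B), find a nonzero vector $(X,Y)$
that is at most $4$ times as long as a shortest one. If $X+Y\neq0$, add $X/(X+Y)$ to the list. Theorem
\ref{ThmHeight} and Proposition \ref{PropGap} show that every solution with $h_K(x)\geq8d$ is found.

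There are $2^{O(s)}\log Q$ lattices. Each is described by a number of bits polynomial in $H_0$,
$\log Q$ and the length of the input. Finding the short vector costs a further factor $2^{O(d)}$. By
(\ref{sQ}) the total time is polynomial.
\end{proof}

\section{Recovering the curves}\label{Curves}

Fix $g\geq1$. In this section a \emph{curve} is an elliptic curve if $g=1$, and a geometrically
hyperelliptic curve of genus $g$ otherwise. Until the final proofs we assume that $S$ contains the
primes above $2$. We begin with a classical reduction, used for example in \cite{Kou}, \cite{Sma} and
\cite{vK}.

\begin{proposition}\label{PropForm}
A curve $C/K$ has good reduction outside $S$ if and only if there is a Galois extension $L/K$,
unramified outside $S$ and of degree at most $(2g+2)!$, over which $C$ is isomorphic to a curve
\begin{equation}\label{model}
Y^2=\delta X(X-1)\prod_{i=1}^{2g-1}(X-\lambda_i)
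\end{equation}
with $\delta\in L(S_L,2)$ and with all $\lambda_i$, $1-\lambda_i$ and $\lambda_i-\lambda_j$
$(i\neq j)$ being $S_L$--units.
\end{proposition}

\begin{proof}
Suppose that $C$ has good reduction outside $S$. Its involution extends to the smooth model over the
$S$--integers. Since $2$ is invertible, the quotient is smooth of genus $0$, and the branch locus is
finite \'etale of degree $2g+2$ (see \cite{LK}). Let $L$ be the splitting field of the branch locus.
Over $L$, move three branch points to $\infty,0,1$, with the origin going to $\infty$ if $g=1$. This
gives an equation (\ref{model}). The branch points stay distinct modulo every prime outside $S_L$,
which is the condition on the $\lambda_i$. So the curve with $\delta=1$ has good reduction outside
$S_L$. If $\delta$ had odd valuation at a prime outside $S_L$, some element of inertia would act as
$-1$ on the Tate module of the Jacobian of $C$. This is impossible.

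Conversely, (\ref{model}) has good reduction outside $S_L$. Smooth models are unique, so good
reduction descends along unramified extensions.
\end{proof}

\begin{lemma}\label{Descent}
Let $L/K$ be Galois of bounded degree, and let $C'/L$ be given by an equation (\ref{model}). The curves
over $K$ that become isomorphic to $C'$ over $L$ can be computed in time polynomial in the length of
the data. Two curves obtained in this way, possibly from different fields, can be tested for
isomorphism over $K$ within the same time.
\end{lemma}

\begin{proof}
An isomorphism between two curves (\ref{model}) induces a M\"obius transformation of $X$ that matches
their branch points, and fixes $\infty$ if $g=1$. There are boundedly many of these, and lifting one to
$Y$ amounts to extracting a square root. So by (A) we can compute all isomorphisms over $L$ between
$C'$ and its Galois conjugates. A bounded search then finds all descent data on $C'$ for $L/K$.

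A descent datum gives a semilinear action of $\Gal(L/K)$ on the space $V$, where
$V=\langle1,X,Y\rangle$ if $g=1$ and $V=H^0(C',\omega^{\otimes3})$ if $g\geq2$. We compute a $K$--basis
of the invariants by linear algebra. For $g=1$ we choose it adapted to the filtration by pole order,
and obtain a Weierstrass equation over $K$. For $g\geq2$, the quadratic relations among the basis
elements define the tricanonical model over $K$.

For the last claim, pass to a compositum of the two fields. Compute all isomorphisms there, and test
whether one of them respects the descent data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ThmCurves}]
Suppose first that $S$ contains the primes above $2$. By Proposition \ref{PropFields} and (A), we list
the Galois extensions $L/K$ of degree at most $(2g+2)!$ unramified outside $S$. By (\ref{DL}),
polynomial time for $(L,S_L)$ is polynomial time for $(K,S)$. So Theorem \ref{ThmSolve} and Proposition
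\ref{PropSelmer} give, in polynomial time, all the equations of Proposition \ref{PropForm}, with
$\delta$ taken modulo squares. We apply Lemma \ref{Descent} to each and remove repetitions. By
Proposition \ref{PropForm}, the result is the required list.

For $g=1$ and general $S$, we first add the primes above $2$ to $S$. This multiplies $N$ by at most
$2^d\leq Q$. We then use Tate's algorithm \cite{Tat} to discard the curves with bad reduction at an
added prime $\pK$. On an integral model with discriminant $\Delta$ this takes $O(1+\ord_\pK\Delta)$
steps, which can be done modulo $\pK^{O(d+\ord_\pK\Delta)}$. The residue field has at most $2^d$
elements, so its equations can be solved by trial.
\end{proof}

\begin{proof}[Proof of Corollary \ref{CorJ}]
Add the primes above $2$ to $S$, and put $L=K(E[2])$, so that $[L:K]\leq6$. By the proof of Proposition
\ref{PropForm}, $L/K$ is unramified outside $S$ and a Legendre parameter $\lambda$ of $E$ solves
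(\ref{unit}) for $(L,S_L)$. Theorem \ref{ThmHeight} and (\ref{DL}) give
$h_L(\lambda)\leq C_\epsilon^{\,d}(DN)^{3+\epsilon}$, after changing $C_\epsilon$. Since $j_E$ is a
fixed rational function of $\lambda$ of degree $6$, we have $h_K(j_E)\leq6h_L(\lambda)+O(d)$. The last
claim follows from (\ref{sQ}).
\end{proof}

\section{Examples}\label{Examples}

\subsection{Class field towers}

Let $K$ run through an infinite unramified tower, which exists by Golod and Shafarevich \cite{GoS}. Let
$S$ be the set of primes above $2$. Then $Q=2^{O(d)}$, so our algorithm takes $2^{O(d)}$ steps, up to a
factor polynomial in the length of the input.

The curve $Y^2=X^3-11X-14$ has discriminant $2^9$ and $j\neq0,1728$. Its quadratic twists by the
classes of $\OK^*/\OK^{*2}$ have good reduction outside $S$ and are pairwise non--isomorphic. There are
at least $2^{d/2}$ of them, which is at least $Q^c$ for some fixed $c>0$. So no algorithm can solve the
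problem for all $K$ and $S$ in time $Q^{o(1)}$.

\subsection{Integral points without Mordell--Weil groups}

The step for which \cite{CL} needs Mordell--Weil groups is the search for $S$--integral points. This
can also be done in polynomial time.

\begin{corollary}
Given $K$, $S$ and a Weierstrass equation $E$ with $S$--integral coefficients and $S$--unit
discriminant, the $S$--integral points of $E$ can be listed in deterministic polynomial time.
\end{corollary}

\begin{proof}
We may add the primes above $2$ to $S$ and discard the extra points at the end. Let $P$ be an
$S$--integral point and choose $R$ with $2R=P$. The field $L=K(E[2],R)$ has degree at most $24$ over $K$
and is unramified outside $S$. Let $e_1,e_2$ be the abscissae of two points of order $2$. Modulo a prime
outside $S_L$, the point $R$ is not killed by $2$. Hence $X(R)-e_1$ and $X(R)-e_2$ are $S_L$--units, and
so is $e_2-e_1$. Therefore $(X(R)-e_1)/(e_2-e_1)$ solves (\ref{unit}) for $(L,S_L)$. Proposition
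\ref{PropFields} and Theorem \ref{ThmSolve} list the candidates for $X(R)$. The duplication formula
then gives the candidates for $X(P)$, which we test.
\end{proof}

\end{document}
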